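\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\dbA{{\mathbb A}}\def\dbC{{\mathbb C}}\def\dbN{{\mathbb N}}
\def\dbP{{\mathbb P}}\def\dbR{{\mathbb R}}\def\dbZ{{\mathbb Z}}
\def\calA{{\mathcal A}}\def\calB{{\mathcal B}}\def\calG{{\mathcal G}}
\def\calL{{\mathcal L}}\def\calO{{\mathcal O}}\def\calV{{\mathcal V}}
\def\bfh{{\mathbf h}}\def\bfn{{\mathbf n}}\def\bfu{{\mathbf u}}\def\bfv{{\mathbf v}}
\def\grC{{\mathfrak C}}\def\grg{{\mathfrak g}}\def\grm{{\mathfrak m}}
\def\eps{\varepsilon}\def\lam{\lambda}\def\kap{\kappa}\def\sig{\sigma}\def\ome{\omega}
\def\le{\leqslant}\def\ge{\geqslant}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Dimension growth]{Dimension growth for sets of small doubling}
\author{Claude}
\date{Autonomous unpublished manuscript}
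\subjclass[2020]{11D45, 11B30, 11P70, 14G05}
\keywords{Determinant method, dimension growth, generalised arithmetic progressions}
\begin{abstract}
Let $A$ be a finite set of real numbers having bounded doubling. We show that an affine variety of dimension $r$ and degree $d\ne 3$, other than a cylinder over a curve, has $O(|A|^{r-1+\eps})$ points with coordinates in $A$. The exponent is best possible. The proof rests on a determinant method that operates in every dimension, and in generalised arithmetic progressions of every rank.
\end{abstract}
\maketitle

\section{Introduction}
The dimension growth theorem asserts that, with obvious exceptions, the trivial bound for the number of integral points on a variety within a box may be improved by almost a full power of the side of the box. Our purpose is to show that the interval of integers may be replaced in this statement by any set of real numbers having a small sumset.

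By a {\it variety} we mean an irreducible closed subset of a complex affine or projective space. When $X\subseteq \dbC^n$ is a variety of dimension $r$ and degree $d$, and $A$ is any finite set of numbers, one has the Schwartz--Zippel bound
\begin{equation}\label{1.1}
|X\cap A^n|\le d|A|^r.
\end{equation}
We call $X$ a {\it cylinder over a curve} when it is invariant under translation by a linear space of dimension $r-1$. Linear varieties are of this type. Put
$$\theta_d=\begin{cases}1,&\text{when $d\ne 3$,}\\ 2/\sqrt{3},&\text{when $d=3$.}\end{cases}$$
When $A$ is an interval of integers and $X$ is not a cylinder over a curve, the exponent $r$ in (\ref{1.1}) may be reduced to $r-2+\theta_d+\eps$, uniformly in $X$. In this generality the result is due to Vermeulen \cite{Ver2024}, following work of Browning, Heath-Brown and Salberger \cite{BHS2006} and of Salberger \cite{Sal2023}. A survey may be found in \cite{BPW2026}. In \S8 we obtain the same exponent for all real sets of bounded doubling.

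\begin{theorem}\label{theorem1.1}
Let $X\subseteq \dbC^n$ be a variety of dimension $r\ge 2$ and degree $d$ which is not a cylinder over a curve. Suppose that $A\subset \dbR$ is finite and satisfies $|A+A|\le K|A|$. Then for each $\eps>0$, one has
\begin{equation}\label{1.2}
|X\cap A^n|\ll_{n,d,K,\eps}|A|^{r-2+\theta_d+\eps}.
\end{equation}
In particular, when $d\ne 3$, one has $|X\cap A^n|\ll |A|^{r-1+\eps}$.
\end{theorem}

The exponent $r-1$ cannot be lowered, since $X$ may contain a rational linear space of dimension $r-1$. Cylinders must be excluded, as one sees from those over the curve $y=x^d$. Nor may the hypothesis on $A$ be weakened to $|A+A|\le |A|^{1+\eta}$, with $\eta>0$ fixed. Indeed, a construction of Pohoata \cite[Theorem 1.1]{Poh2026} supplies such sets for which the quadric $x+y+(x-y)^2=z+w+(z-w)^2$ has at least $|A|^{2+c}$ points, with $c=c(\eta)>0$.

The problem of improving (\ref{1.1}) for general sets originates with Elekes and Szab\'o \cite{ES2012}. For surfaces in $\dbR^3$ not related to a group law, Solymosi and Zahl \cite{SZ2024} obtain the exponent $12/7$, and power savings in higher dimensions are due to Bays and Breuillard \cite{BB2021}. When $A$ has small doubling in the multiplicative group or on an elliptic curve, optimal savings have been obtained by Harrison, Mudgal and Schmidt \cite{HMS2026}. They make use of uniform forms of the Mordell--Lang conjecture, and these have no counterpart for the additive group. The contrast between the multiplicative and additive settings is emphasised by Das, Pohoata and Sheffer \cite{DPS2024}, who treat certain special polynomials by means of incidence geometry. Theorem \ref{theorem1.1} settles the additive problem over $\dbR$ in every degree save three. In degree three we do not reach the exponent $r-1$, but only match the bound of \cite{Ver2024} for intervals. We make no attempt to quantify the dependence on $K$.

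A {\it progression} of rank $m$ is a set of the shape
\begin{equation}\label{1.3}
P=\{ \ome_0+n_1\ome_1+\ldots +n_m\ome_m: n_j\in \dbZ,\ |n_j|\le L_j\},
\end{equation}
with $\ome_j\in \dbC$ and $L_j\in \dbN$. We put $\vol(P)=\prod_j(2L_j+1)$, and we call $P$ {\it real} when the $\ome_j$ are real. No independence of the $\ome_j$ is assumed. By the theorem of Freiman and Ruzsa (see \cite[Chapter 5]{TV2006}), the set $A$ of Theorem \ref{theorem1.1} lies in a real progression of rank $O_K(1)$ and volume $O_K(|A|)$. If one dissects a progression into intervals and applies the known bounds to each, then the saving is at most the longest side, and this may be as small as $\vol(P)^{1/m}$. The following covering theorem, proved in \S6, makes use of all of the sides at once.

\begin{theorem}\label{theorem1.2}
Let $X$ be a variety of dimension $r$ and degree $d$, let $P$ be a real progression of rank $m$ and volume $N$, and let $\lam\ge 1$. Say that a subvariety $Y\subseteq X$ is exceptional when it is a point, or else $\deg Y<\lam^{\dim Y}$.
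\begin{enumerate}
\item[(i)] When $X\subseteq \dbC^n$, the points of $X$ with coordinates in $P$ lie on $O(N^{r/\lam+\eps})$ exceptional subvarieties.
\item[(ii)] When $X\subseteq \dbP^n$, the points of $X$ with homogeneous coordinates in $P$ lie on $O(N^{(r+1)/\lam+\eps})$ exceptional subvarieties.
\end{enumerate}
The implicit constants depend at most on $n$, $d$, $m$, $\lam$ and $\eps$.
\end{theorem}

When $\lam$ is an integer, the Veronese embeddings of order $\lam$ show that both exponents are sharp. Suppose for the moment that $P=\dbZ\cap [-B,B]$. The case $r=1$ and $\lam=d$ then comprises the theorems of Bombieri and Pila \cite{BP1989} and of Heath-Brown \cite{HB2002}, while for $r=2$ one recognises the exponents $2/\sqrt{d}$ and $3/\sqrt{d}$ of Salberger \cite{Sal2023}. In higher dimensions the customary procedure is to cut down the dimension one step at a time (see \cite{Bro2004, ELV2023, Mar2010}), and the losses accumulate. In part (i), for example, this procedure gives $r(r+1)/(2\lam)$ in place of $r/\lam$.

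We finish with a sketch of the argument. In the determinant method, one shows that a determinant formed from points lying close together is small. It vanishes, and so these points lie on a subvariety. If one starts afresh on each subvariety, then the proximity already paid for is wasted. We aim instead to construct a determinant that is small and yet {\it non-zero}. At a suitable scale, a single cell meets many subvarieties, each rich in points. By induction, each of these supports small non-zero determinants, and we assemble them into a block triangular determinant on the original variety. The new determinant is smaller again, because all of its points lie in one cell. Thus the savings made at different scales multiply. For this to succeed, the saving must be measured by a quantity that is additive over the blocks. We introduce such a quantity in \S2, and compare it with orders of vanishing in \S3. The two steps just described occupy \S\S4 and 5, and they are combined in \S6. The points lying on lines require a separate arithmetic argument, which we give in \S\S7 and 8.

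\section{Preliminary infrastructure}
Throughout, a quantity is {\it bounded} when it is bounded in terms of $\lam$, $\eps$, and the ambient dimensions, degrees and ranks. Implicit constants are bounded in this sense. The value of $\eps$ may change from one occurrence to the next. The degree of an algebraic set is the sum of the degrees of its components. We use B\'ezout's inequality and the elimination of quantifiers without comment. In particular, a constructible condition of bounded complexity which holds at a general point of affine space holds outside a hypersurface of bounded degree, and hence at some integral point of bounded size.

We deduce Theorem \ref{theorem1.2} from a statement in which some of the coordinates cost almost nothing. When $Y\subseteq \dbC^r\times \dbC^n$ is a variety of dimension $w\ge 1$, let $\deg_1Y$ denote the number of points of $Y$ lying above a general affine subspace of $\dbC^r$ of codimension $w$. This number is taken to be $0$ unless the projection of $Y$ to $\dbC^r$ has dimension $w$. We fix $\lam\ge 1$, and call $Y$ {\it small} when it is a point, or else $\deg_1Y<\lam^{\dim Y}$.

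\begin{theorem}\label{theorem2.1}
Let $X\subseteq \dbC^r\times \dbC^n$ be a variety of degree at most $d$, and let $P_0,\ldots ,P_r$ and $Q_0,\ldots ,Q_n$ be real progressions of rank at most $m$. Put $U=\prod_i\vol(P_i)$ and $U'=\prod_j\vol(Q_j)$. Then the points of $X$ of the shape
\begin{equation}\label{2.1}
(x_1/x_0,\ldots ,x_r/x_0,\, x_1'/x_0',\ldots ,x_n'/x_0')\qquad (x_i\in P_i,\ x_j'\in Q_j,\ x_0x_0'\ne 0)
\end{equation}
lie on $O(U^{1/\lam}(UU')^\eps)$ small subvarieties of $X$.
\end{theorem}

The notation that follows remains in force until the end of \S6. We may suppose that at least one point (\ref{2.1}) lies on $X$. On attaching to $\ome_0$ in (\ref{1.3}) a coefficient equal to $1$, we may regard the $x_i$ as real linear forms in an integral vector $\bfu$, and the $x_j'$ as real linear forms in an integral vector $\bfv$. Here
\begin{equation}\label{2.2}
|u_j|\le B_j,\qquad B_j\ge 1,\qquad \prod_jB_j\le U\qquad \text{and}\qquad |v_j|\le U'.
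\end{equation}
Let $D$ be the total number of coordinates of $\bfu$ and $\bfv$. Define
$$\dbA=\{(\bfu,\bfv)\in \dbC^D:x_0(\bfu)=x_0'(\bfv)=1\},$$
and let $\pi:\dbA\rightarrow \dbC^r\times \dbC^n$ be the map $(x_1,\ldots ,x_r,x_1',\ldots ,x_n')$. For each point (\ref{2.1}) on $X$, choose one integral representative $(\bfu,\bfv)$, and put $z=(\bfu/x_0,\bfv/x_0')$. These real points $z$ form a finite set $T^*\subseteq \pi^{-1}(X)$. When $T\subseteq T^*$, let $\mu(T)$ be the least number of small subvarieties of $X$ needed to cover $\pi(T)$. The function $\mu$ is monotone and subadditive, and we seek to bound $\mu(T^*)$.

Let $\calA_{\tau,\sig}$ denote the space of functions on $\dbA$ defined by forms of degree $\tau$ in $\bfu$ and degree $\sig$ in $\bfv$. Since $x_0=x_0'=1$ on $\dbA$, these spaces increase with $\tau$ and $\sig$. Put
$$e=\lceil \lam^r\rceil,\qquad C_0=e+r\qquad \text{and}\qquad C=C_0+r+1.$$
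We take $s$ to be a bounded integer, large in terms of $C$, $D$ and $\eps$, and we write $t=s^2$ and $\calA=\calA_{t,s}$. When $f\in \calA$ and $z\in T^*$, we denote by $f[z]=x_0^t(x_0')^sf(z)$ the value of the associated form at the integral representative of $z$.

When $V\subseteq \dbA$ is a variety and $I$ is an ideal of $\dbC[\dbA]$, let $h_{I,V}(\tau,\sig)$ be the dimension of the restriction of $I\cap \calA_{\tau,\sig}$ to $V$. The additive quantity promised in the introduction is
\begin{equation}\label{2.3}
\kap(I,V)=\lam \sum_{0\le \tau\le t-C}h_{I,V}(\tau,s-C).
\end{equation}
Let $T\subseteq T^*$ and $H>0$. We say that $V$ is {\it $H$-concentrated on $T$} when, for every ideal $I$, there are $h=h_{I,V}(t,s)$ points $z_1,\ldots ,z_h\in T\cap V$ with the following properties.
\begin{enumerate}
\item[(a)] Each $f\in I\cap \calA$ vanishing at $z_1,\ldots ,z_h$ vanishes on $V$.
\item[(b)] One has $|\det (f_i[z_j])|\le H^{-\kap(I,V)}$ whenever $f_1,\ldots ,f_h\in I\cap \calA$ satisfy
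\begin{equation}\label{2.4}
\sum_{i=1}^h|f_i[z]|^2\le 1\qquad (z\in T).
\end{equation}
\end{enumerate}
An empty determinant is equal to $1$. This property persists when $T$ is enlarged or $H$ is diminished, and by considering the unit ideal one sees that it forces $V$ to meet $T$. The determinant in (b) vanishes unless the $f_i$ are linearly independent on $V$. Its modulus is at most $1$, by Hadamard's inequality, and so each point of $T$ is $1$-concentrated on $T$. Note finally that a unitary transformation of $f_1,\ldots ,f_h$ affects neither (\ref{2.4}) nor the modulus of the determinant.

We require the algebraic lemma of Yomdin and Gromov, whose use in the determinant method goes back to Pila and Wilkie \cite{PW2006}.

\begin{lemma}\label{lemma2.2}
Let $\Sigma\subseteq [-1,1]^l$ be a semialgebraic set of dimension at most $w$, and let $R\in \dbN$. Then $\Sigma$ is the union of the images of $O(1)$ maps $(0,1)^w\rightarrow \Sigma$ of class $C^R$, all of whose partial derivatives of order at most $R$ are bounded by $1$. The implicit constant depends only on $l$, $w$, $R$, and the number and degrees of the polynomials defining $\Sigma$.
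\end{lemma}

\begin{proof} See \cite{Gro1987} and \cite{Bur2008}, or \cite[\S5]{PW2006}.
\end{proof}

\section{Orders of vanishing}
In this section $Y\subseteq \dbC^r\times \dbC^n$ is a variety of dimension $w$ which is not small, so that $1\le w\le r$. The bidegree of a polynomial refers to the two factors of the ambient space.

\begin{lemma}\label{lemma3.1}
When $\sig\in \dbN$, the polynomials of bidegree at most $(\sig+e,e)$ restrict to a space of dimension at least $(\lam \sig)^w/w!$ on $Y$.
\end{lemma}

\begin{proof} Let $\ell_1,\ldots ,\ell_w$ be general linear forms on $\dbC^r$. The function field of $Y$ has degree $\deg_1Y\ge \lam^w$ over $\dbC(\ell_1,\ldots ,\ell_w)$, and a general linear form $\ell_0$ on $\dbC^r\times \dbC^n$ is a primitive element. Hence the products $\ell_0^i\ell_1^{\beta_1}\cdots \ell_w^{\beta_w}$, with $0\le i<\lceil \lam^w\rceil$ and $|\beta|\le \sig$, are linearly independent on $Y$.
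\end{proof}

Let $y$ be a smooth point of $Y$, let $\calO$ be the ring of holomorphic germs on $Y$ at $y$, and let $\grm$ be its maximal ideal. When $G$ is a finite dimensional subspace of $\calO^k$, we put
$$\ord(G)=\sum_{j\ge 1}\dim (G\cap \grm^j\calO^k).$$
This is the sum of the orders of vanishing of the members of a basis adapted to the filtration by order. We bound it by combining initial monomials with the Brunn--Minkowski inequality, an idea that derives from Okounkov \cite{Oko1996}.

\begin{lemma}\label{lemma3.2}
Let $G$ and $G_\sig$ $(\sig\in \dbN)$ be finite dimensional subspaces of $\calO^k$. Suppose that $aG_\sig\subseteq G$ for every polynomial $a$ of bidegree at most $(\sig+C_0,C_0)$. Then
$$\ord(G)\ge w\lam \sum_{\sig>r}\dim G_\sig .$$
\end{lemma}

\begin{proof} Some $w$ of the affine coordinates, translated so as to vanish at $y$, serve as local coordinates $\zeta_1,\ldots ,\zeta_w$. Order the pairs $(\beta,i)$, with $\beta\in \dbZ_{\ge 0}^w$ and $1\le i\le k$, first by $|\beta|$, then lexicographically by $\beta$, and then by $i$. The initial pair of a non-zero element of $\calO^k$ is the least $(\beta,i)$ for which $\zeta^\beta$ occurs in its $i$th component. A space of dimension $h$ has precisely $h$ initial pairs, and multiplication by a non-zero germ adds to $\beta$ the initial exponent of that germ.

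Fix $i$, and let $\calG$ and $\calG_\sig$ be the sets of $\beta$ for which $(\beta,i)$ is an initial pair of $G$ and of $G_\sig$, respectively. On summing over $i$, we see that it suffices to prove that
\begin{equation}\label{3.1}
\sum_{\beta\in \calG}|\beta|\ge w\lam \sum_{\sig>r}|\calG_\sig|.
\end{equation}
Write $|\calG|=g=b^w/w!$ with $b\ge 0$, and put $E=[0,1)^w$. Amongst subsets of $[0,\infty)^w$ of volume $g$, the integral of the sum of the coordinates is least for the simplex on which this sum is at most $b$. By applying this observation to $\calG+E$, we find that
\begin{equation}\label{3.2}
\sum_{\beta\in \calG}|\beta|\ge \max \Bigl\{ 0,\frac{wgb}{w+1}-\frac{wg}{2}\Bigr\} \ge \frac{wg(b-r)_+}{w+1}.
\end{equation}

Let $\calB$ be the set of initial exponents of the space described in Lemma \ref{lemma3.1}. A product of distinct local coordinates has bidegree at most $(r,r)$, and so our hypothesis implies that $\calG_\sig+\calB+\{0,1\}^w\subseteq \calG$. Hence
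$$(\calG_\sig+E)+(\calB+E)\subseteq \calG+E.$$
When $\calG_\sig$ is non-empty, the Brunn--Minkowski inequality gives $|\calG_\sig|^{1/w}+|\calB|^{1/w}\le g^{1/w}$. In any case, therefore, one has $|\calG_\sig|\le (b-\lam\sig)_+^w/w!$. It follows that
$$\sum_{\sig>r}|\calG_\sig|\le \int_r^\infty \frac{(b-\lam \sig)_+^w}{w!}\,{\rm d}\sig =\frac{(b-\lam r)_+^{w+1}}{\lam (w+1)!}\le \frac{g(b-r)_+}{\lam(w+1)},$$
and (\ref{3.1}) is now a consequence of (\ref{3.2}).
\end{proof}

\section{The gluing step}
By a {\it section} of a variety $W\subseteq \dbA$, we mean the set of zeros in $W$ of an element of $\calA$ which does not vanish identically on $W$. Concentration passes without loss from a sufficiently large family of subvarieties to $W$ itself.

\begin{lemma}\label{lemma4.1}
Suppose that, for each section $Z$ of $W$, some subvariety of $W$ not contained in $Z$ is $H$-concentrated on $T$. Then $W$ is $H$-concentrated on $T$.
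\end{lemma}

\begin{proof} Since $\calA$ has finite dimension, there are subvarieties $V_1,\ldots ,V_k$ of $W$, each $H$-concentrated on $T$, such that any element of $\calA$ vanishing on all of them vanishes on $W$. Given an ideal $I$, let $I_l$ be the ideal of those elements of $I$ which vanish on $V_1,\ldots ,V_{l-1}$. Then for $\tau\le t$ and $\sig\le s$, one has
$$h_{I,W}(\tau,\sig)=\sum_{l=1}^kh_{I_l,V_l}(\tau,\sig),$$
whence
\begin{equation}\label{4.1}
\kap(I,W)=\sum_{l=1}^k\kap(I_l,V_l).
\end{equation}
We take $z_1,\ldots ,z_h$ to be the points associated with the pairs $(I_l,V_l)$, listed in order of increasing $l$. If $f\in I\cap \calA$ vanishes at these points, then it vanishes successively on $V_1,\ldots ,V_k$, and hence on $W$. This confirms (a).

Now let $f_1,\ldots ,f_h\in I\cap \calA$ satisfy (\ref{2.4}), and be independent on $W$. Their span maps isomorphically onto the restriction of $I\cap \calA$ to $W$. After a unitary transformation, therefore, they fall into $k$ groups, the $l$th of which consists of $h_{I_l,V_l}(t,s)$ elements of $I_l$. The matrix $(f_i[z_j])$ is then block triangular. Each group satisfies (\ref{2.4}), so that the determinant of the $l$th diagonal block has modulus at most $H^{-\kap(I_l,V_l)}$. Thus (b) follows from (\ref{4.1}).
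\end{proof}

\section{The rescaling step}
We next show that concentration on a cell of volume $\rho^w$ yields concentration on the whole set, with a gain of $\rho^{-w}$. Here $w$ is the dimension of $\pi(W)$, and not that of $W$. It is for this reason that the ranks of the progressions do not affect our exponents.

\begin{lemma}\label{lemma5.1}
Let $W\subseteq \pi^{-1}(X)$ be a variety of bounded degree. Suppose that the closure $Y$ of $\pi(W)$ is not small, and put $w=\dim Y$. Then there is a proper closed subset $W'$ of $W$, of bounded degree, with the following property. Any set $T\subseteq T^*\cap (W\setminus W')$ lying in no section of $W$ is the union of $O(1)$ sets $T_0$, each equipped with a map $\psi:T_0\rightarrow (0,1)^w$. Moreover, whenever $\grC$ is a cube of side $\rho\le 1$ and $W$ is $H$-concentrated on $\psi^{-1}(\grC)$, then $W$ is $c\rho^{-w}H$-concentrated on $T$, where $c\gg 1$.
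\end{lemma}

\begin{proof} Let $F$ be the restriction of $\calA$ to $W$. By a {\it relation} we mean a triple $(a,f,f')$, in which $a$ is a polynomial of bidegree at most $(t,s)$, and $f,f'\in F$ satisfy $(a\circ \pi)f=f'$ on $W$. When $y\in Y$, put
$$\calV(y)=\{ \ell\in F^*:\text{$a(y)\ell(f)=\ell(f')$ for every relation $(a,f,f')$}\}.$$
Evaluation at any point $p\in W$ belongs to $\calV(\pi(p))$. Also, the space $\calV(y)$ is the kernel of a matrix of bounded size whose entries are polynomials in $y$ of bounded degree. Let $Y^\circ$ be the set of smooth points of $Y$ at which this matrix has its greatest rank on $Y$, and put $W'=W\setminus \pi^{-1}(Y^\circ)$. Then $W'$ is a proper closed subset of bounded degree, and $\calV$ is a holomorphic vector bundle over $Y^\circ$.

Since $T$ lies in no section, the expression $\max_{z\in T}|f[z]|$ defines a norm on $F$. Choose a Hermitian norm $\|\cdot\|$ that agrees with it to within a bounded factor. When $z\in T$, the functional $\ell_z:f\mapsto f[z]$ then has norm $O(1)$, and it lies in $\calV(\pi(z))$. Fix an orthonormal basis of $F^*$, and let $\Pi(y)$ be the matrix of the orthogonal projection onto $\calV(y)$. Take $M_1>0$ so large that $|\pi(z)|\le M_1$ for $z\in T$. The set
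$$\Sigma=\{ (y/M_1,\Pi(y)):y\in Y^\circ \cap \dbR^{r+n},\ |y|\le M_1\}$$
is semialgebraic of bounded complexity, has dimension at most $w$, and has all coordinates of modulus at most $1$. We apply Lemma \ref{lemma2.2} to $\Sigma$ with $R=\lceil r\lam t\dim \calA\rceil$, noting from (\ref{2.3}) that $R\ge w\kap(I,W)$ for every ideal $I$. Each of the resulting maps has the shape $\xi\mapsto (y(\xi)/M_1,\Pi(y(\xi)))$. We let $T_0$ be the set of $z\in T$ for which $\pi(z)$ lies in the image of $y(\cdot)$, and we choose $\psi(z)$ so that $y(\psi(z))=\pi(z)$.

Suppose that $W$ is $H$-concentrated on $\psi^{-1}(\grC)$. Select $z_0\in \psi^{-1}(\grC)$, and put $\xi_0=\psi(z_0)$ and $y_0=\pi(z_0)$. Let $\ell_1(y),\ldots ,\ell_k(y)$ be a holomorphic frame for $\calV$ near $y_0$, and associate with $f\in F$ the germ
$$\widehat f=(\ell_1(y)(f),\ldots ,\ell_k(y)(f))\in \calO^k.$$
If $\widehat f=0$, then $f$ vanishes on a neighbourhood of $z_0$ in $W$, and so $f=0$. Furthermore, one has $a\widehat f=\widehat{f'}$ for every relation. Given an ideal $I$, let $G$ be the image of $I\cap \calA$ in $\calO^k$, and let $G_\sig$ be that of $I\cap \calA_{t-C_0-\sig,s-C_0}$, with $G_\sig=0$ for $\sig>t-C_0$. The hypothesis of Lemma \ref{lemma3.2} is satisfied, and so (\ref{2.3}) yields
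\begin{equation}\label{5.1}
\ord(G)\ge w\kap(I,W).
\end{equation}

We claim that whenever $\widehat f$ vanishes to order $j$, one has
\begin{equation}\label{5.2}
f[z]\ll \|f\|\rho^{\min\{j,R\}}\qquad (z\in \psi^{-1}(\grC)).
\end{equation}
To see this, let $\Phi(\xi)$ be the linear form $\ell\mapsto (\Pi(y(\xi))\ell)(f)$ on $F^*$. The derivatives of $\Phi$ of order at most $R$ are $O(\|f\|)$. Since $y(\cdot)$ is continuously differentiable, the ratio $|\Phi(\xi)|/|\xi-\xi_0|^j$ has a finite upper limit as $\xi\rightarrow \xi_0$. Hence the derivatives of $\Phi$ of order less than $\min\{j,R\}$ vanish at $\xi_0$. But $f[z]=\Phi(\psi(z))(\ell_z)$, and so (\ref{5.2}) follows from Taylor's theorem.

Finally, let $z_1,\ldots ,z_h\in \psi^{-1}(\grC)$ be the points associated with $I$ by our hypothesis. Property (a) already holds. Let $f_1,\ldots ,f_h\in I\cap \calA$ be independent on $W$, and satisfy (\ref{2.4}) on $T$. After a unitary transformation, the orders $j_i$ of the germs $\widehat f_i$ have sum $\ord(G)$. Put $j_i'=\min\{j_i,R\}$ and $\kap=\kap(I,W)$, so that $\sum_ij_i'\ge w\kap$ by (\ref{5.1}). We have $\|f_i\|\ll 1$, and so (\ref{5.2}) shows that for some bounded $C_1\ge 1$, the functions $C_1^{-1}\rho^{-j_i'}f_i$ satisfy (\ref{2.4}) on $\psi^{-1}(\grC)$. Consequently,
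$$|\det(f_i[z_j])|\le C_1^h(\rho^{-w}H)^{-\kap}.$$
When $\kap\ne 0$ one has $\kap\ge 1$, and (b) follows with $c=C_1^{-\dim \calA}$. When $\kap=0$, it follows from Hadamard's inequality.
\end{proof}

\section{The iterative process}
We first locate a scale at which Lemma \ref{lemma4.1} is applicable.

\begin{lemma}\label{lemma6.1}
Let $W\subseteq \dbA$ be a variety of positive dimension, let $T_0\subseteq T^*\cap W$ be non-empty, and let $\psi:T_0\rightarrow [0,1)^w$, where $w\ge 1$. Write $M_0=\mu(T_0)$, let $J$ be the least integer with $2^J>M_0$, and put $\Theta=M_0/(2^{w+1}J)$. Then one of the following holds.
\begin{enumerate}
\item[(i)] Some section $Z$ of $W$ satisfies $\mu(T_0\cap Z)\ge M_0/2$.
\item[(ii)] There is a cube $\grC$ of side $\rho\le 1$ such that, for each section $Z$, there is a section $Z'$ with
$$\mu\bigl( (\psi^{-1}(\grC)\cap Z')\setminus Z\bigr) >\Theta \rho^w.$$
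\end{enumerate}
\end{lemma}

\begin{proof} Suppose that (ii) fails. Then to each dyadic cube $\grC\subseteq [0,1)^w$ of side $2^{-j}$, with $0\le j\le J$, we may attach a section $Z_\grC$ such that
\begin{equation}\label{6.1}
\mu\bigl( (\psi^{-1}(\grC)\cap Z')\setminus Z_\grC\bigr) \le \Theta 2^{-jw}
\end{equation}
for every section $Z'$. When $j=J$ the right hand side is less than $1$. Since each point of $W$ lies in a section, one then has $\psi^{-1}(\grC)\subseteq Z_\grC$.

Let $Z$ be the section attached to the unit cube, and consider $z\in T_0\setminus Z$. By following the dyadic cubes that contain $\psi(z)$, we find a cube $\grC$ of side $2^{-j}$, with $j<J$, and a child $\grC'$ of $\grC$, for which $z\in (\psi^{-1}(\grC)\cap Z_{\grC'})\setminus Z_\grC$. There are $2^{(j+1)w}$ such pairs for each $j$. By (\ref{6.1}) and subadditivity, we obtain $\mu(T_0\setminus Z)\le 2^wJ\Theta=M_0/2$, and so (i) holds.
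\end{proof}

Put $\calL=1+\log \mu(T^*)$.

\begin{lemma}\label{lemma6.2}
Let $W\subseteq \pi^{-1}(X)$ be a variety of dimension $v$ and bounded degree, and let $T\subseteq T^*\cap W$ be non-empty. Then some subvariety of $W$ is $H$-concentrated on $T$, with $H\gg \mu(T)\calL^{-v}$.
\end{lemma}

\begin{proof} We proceed by induction on $v$. There are at most $D$ steps, so that all degrees encountered remain bounded. Write $M=\mu(T)$. If the closure of $\pi(W)$ is small, as it is when $v=0$, then $M=1$, and any point of $T$ serves. We suppose henceforth that it is not small. Observe that if a proper closed subset $Z$ of $W$, of bounded degree, satisfies $\mu(T\cap Z)\gg M$, then so does one of its components, and the inductive hypothesis completes the proof.

In particular, we may suppose that $\mu(T\setminus W')\ge M/2$, with $W'$ as in Lemma \ref{lemma5.1}. We replace $T$ by $T\setminus W'$, and may then suppose also that $T$ lies in no section. One of the sets $T_0$ supplied by Lemma \ref{lemma5.1} has $\mu(T_0)\gg M$, and we apply Lemma \ref{lemma6.1} to it. The observation above disposes of case (i), and so we consider the cube $\grC$ of case (ii).

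Let $Z$ be any section. Some component $W_1$ of the associated section $Z'$ contains a non-empty set $T_1\subseteq \psi^{-1}(\grC)\setminus Z$ with $\mu(T_1)\gg \rho^wM/\calL$. By the inductive hypothesis, a subvariety $V$ of $W_1$ is $H_1$-concentrated on $T_1$, where $H_1\gg \rho^wM\calL^{-v}$ may be taken independent of $Z$. Since $V$ meets $T_1$, it is not contained in $Z$, and it is also $H_1$-concentrated on $\psi^{-1}(\grC)$. It follows from Lemma \ref{lemma4.1} that $W$ is $H_1$-concentrated on $\psi^{-1}(\grC)$. Lemma \ref{lemma5.1} now shows that $W$ is $c\rho^{-w}H_1$-concentrated on $T$, and this completes the induction.
\end{proof}

It remains to exploit the integrality of our points. As in \cite{Bro2004, Sal2023}, we work with a basis of standard monomials.

\begin{proof}[Proof of Theorem \ref{theorem2.1}]
By applying Lemma \ref{lemma6.2} to a suitable component of $\pi^{-1}(X)$, we obtain a variety $V$ which is $H$-concentrated on $T^*$, with
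\begin{equation}\label{6.2}
H\gg \mu(T^*)\calL^{-D}.
\end{equation}
We take $I$ to be the unit ideal, and write
$$h(\tau,\sig)=h_{I,V}(\tau,\sig),\qquad h=h(t,s),\qquad \nu=\sum_{0\le \tau<t}h(\tau,s).$$
Fix a monomial order on $\dbC[\bfu,\bfv]$, and consider the standard monomials of the ideal generated by the bihomogeneous forms vanishing on $V$. Those of bidegree $(\tau,\sig)$ form a basis for the restriction of $\calA_{\tau,\sig}$ to $V$, and any divisor of a standard monomial is standard. Let $\Lambda$ be the set of exponents $(\alpha,\gamma)$ of the standard monomials $\bfu^\alpha\bfv^\gamma$ of bidegree $(t,s)$. For each fixed $j$, the monomials $u_j^{-i}\bfu^\alpha\bfv^\gamma$, with $(\alpha,\gamma)\in \Lambda$ and $1\le i\le \alpha_j$, are standard and distinct. Hence
\begin{equation}\label{6.3}
\sum_{(\alpha,\gamma)\in \Lambda}\alpha_j\le \nu,
\end{equation}
and by summing over $j$ we obtain $th\le D\nu$.

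Next, count the pairs consisting of a standard monomial of bidegree $(\tau,\sig)$ and its quotient by a variable $v_j$, each with weight $\gamma_j$. This gives $\sig h(\tau,\sig)\le (\sig+D)h(\tau,\sig-1)$. Since $h(\tau,s)\le h$ for $\tau\le t$, we deduce from (\ref{2.3}) that
\begin{equation}\label{6.4}
\kap(I,V)\ge \lam \Bigl( 1+\frac{D}{s-C}\Bigr)^{-C}(\nu-Ch)\ge (1-\eps)\lam \nu,
\end{equation}
provided that $s$ is large enough.

Let $z_1,\ldots ,z_h$ be the points associated with $I$. In view of (a), the determinant formed by evaluating the monomials of $\Lambda$ at their integral representatives is a non-zero integer. By (\ref{2.2}), these monomials satisfy (\ref{2.4}) after division by $h^{1/2}(U')^s\prod_jB_j^{\alpha_j}$. Thus (b) and (\ref{6.3}) show that
$$1\le h^{h/2}(U')^{sh}U^\nu H^{-\kap(I,V)}.$$
We have $sh\le D\nu/s\le \eps \nu$, and $h$ is bounded. It therefore follows from (\ref{6.4}) that $H\ll U^{1/\lam}(UU')^\eps$. Since $\calL\ll \mu(T^*)^\eps$, the theorem follows from (\ref{6.2}).
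\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1.2}]
In case (i), choose linear forms $\ell_1,\ldots ,\ell_r$ with bounded integral coefficients, having no common zero on the part at infinity of the projective closure of $X$. Embed $X$ in $\dbC^r\times \dbC^n$ by means of $x\mapsto (\ell_1(x),\ldots ,\ell_r(x),x)$. Then $\deg_1Y=\deg Y$ for each subvariety $Y$ of positive dimension, so that the small subvarieties are precisely the exceptional ones. Each set $\ell_i(P^n)$ lies in a real progression of rank $m$ and volume $O(N)$. We may therefore apply Theorem \ref{theorem2.1} with $P_0=Q_0=\{1\}$ and $U\ll N^r$. In case (ii), we choose $\ell_0,\ldots ,\ell_r$ with no common zero on $X$, and argue likewise on each chart $\ell_i\ne 0$. Here we take $x_0=x_0'=\ell_i$, and we have $U\ll N^{r+1}$.
\end{proof}

\section{Divisors in progressions}
Theorem \ref{theorem1.2} says nothing about the number of points on each exceptional line. In order to count these points we need a substitute for the divisor function. We follow Chang \cite{Cha2003} in transferring a progression to a number field. The first lemma below, and the case $k=1$ of the second, are essentially contained in her work.

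\begin{lemma}\label{lemma7.1}
Let $\ome\in \dbC^m$, $k\in \dbN$ and $B\ge 2$. Then there are a number field $L$ of bounded degree, a natural number $q\le B^{O(1)}$, and a point $\ome^*\in (q^{-1}O_L)^m$ whose conjugates have size at most $B^{O(1)}$, with the following property. Whenever $g$ is a polynomial of degree at most $k$, with integral coefficients of modulus at most $B$, one has $g(\ome)=0$ if and only if $g(\ome^*)=0$.
\end{lemma}

\begin{proof} Those polynomials $g$ that vanish at $\ome$ are spanned by $O(1)$ of their number. Let $Z$ be their common zero set, and let $Z_0$ be a component through $\ome$, of dimension $w$, say. Some coordinate projection $Z_0\rightarrow \dbC^w$ is dominant. Remove from $Z_0$ the zeros of the remaining $B^{O(1)}$ polynomials $g$, the other components of $Z$, and the points not isolated in their fibres. The set removed lies in a proper closed subset of degree $B^{O(1)}$. The projection of what remains therefore contains the complement of a hypersurface of degree $B^{O(1)}$, and hence contains an integral point of size $B^{O(1)}$. Let $\ome^*$ be a remaining point above it. Then $\ome^*$ is an isolated solution of $O(1)$ equations of bounded degree, with integral coefficients of size $B^{O(1)}$. By the geometric and arithmetic B\'ezout inequalities (see \cite[\S2]{KPS2001}), such a point has bounded degree and logarithmic height $O(\log B)$. The conclusion follows.
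\end{proof}

We apply this lemma to the generators of a progression $P$ of volume $N\ge 2$, taking $B$ to be a large bounded power of $N$. We obtain an injection $a\mapsto a^*$ of $P$ into $q^{-1}O_L$ which preserves polynomial relations of bounded degree having bounded integral coefficients. Two standard facts are then available, uniformly in $L$. First, a non-zero integer of $L$ with conjugates of size $N^{O(1)}$ has $O(N^\eps)$ ideal divisors. Second, a non-zero ideal has $O(N^\eps)$ generators with conjugates of this size. The second fact holds because the quotient of two such generators is a unit of logarithmic height $O(\log N)$, while in bounded degree there are $O(1)$ roots of unity and the lattice of units has minimum $\gg 1$.

\begin{lemma}\label{lemma7.2}
Let $P$ be a progression of bounded rank and volume $N$, let $\beta\in P$ be non-zero, and let $k$ be bounded. Then there are $O(N^\eps)$ non-zero elements $\alpha\in P$ for which $\beta/\alpha$ is a root of a monic polynomial of degree $k$ whose other coefficients lie in $P$.
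\end{lemma}

\begin{proof} A relation $\beta^k+c_1\alpha\beta^{k-1}+\ldots +c_k\alpha^k=0$ persists on passing to $L$, and shows that $q\beta^*/\alpha^*$ is an algebraic integer. Hence $q\alpha^*$ divides $q^2\beta^*$, and the two facts just recorded complete the proof.
\end{proof}

\begin{lemma}\label{lemma7.3}
Let $P$ be a real progression of volume $N$ with $\ome_0=0$, and let $Q_0,\ldots ,Q_n$ be real progressions of volume $N^{O(1)}$, all of bounded rank. Let $Y\subseteq \dbC\times \dbC^n$ be a curve of bounded degree with $\deg_1Y\ge 2$. Then there are $O(N^{1+\eps})$ pairs $(a,b)\in P^2$, with $b\ne 0$, for which $Y$ contains a point
$$(a/b,x_1'/x_0',\ldots ,x_n'/x_0')\qquad (x_j'\in Q_j,\ x_0'\ne 0).$$
\end{lemma}

\begin{proof} Let $\calB\subset \dbR^m$ be the box defining $P$, and put $\phi(\bfn)=q(n_1\ome_1^*+\ldots +n_m\ome_m^*)$. When $\grg$ is a non-zero ideal of $O_L$, let $\varrho(\grg)$ be the number of integral vectors $\bfn\in 2\calB$ with $0\ne \phi(\bfn)\in \grg$. The bound for the number of ideal divisors gives
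\begin{equation}\label{7.1}
\sum_\grg \varrho(\grg)\ll N^{1+\eps}.
\end{equation}

We classify the pairs $(a,b)$ according to the ideal $\grg$ generated by $qa^*$ and $qb^*$, and we fix an ideal that occurs. The lattice $\phi^{-1}(\grg)\subseteq \dbZ^m$ has at most $2\varrho(\grg)$ points in $\calB$, since those in the kernel of $\phi$ may be translated by one that is not. By the discrete John theorem \cite[Lemma 3.36]{TV2006}, the points of a lattice within a symmetric convex body lie in a progression of rank at most $m$ whose volume is comparable with their number. Hence $a$ and $b$ lie in a real progression, depending only on $\grg$, of volume $O(\varrho(\grg))$. We apply Theorem \ref{theorem2.1} to $Y$ with $r=1$ and $\lam=2$. The only small subvarieties are points, and so there are $O(\varrho(\grg)N^\eps)$ possible ratios $a/b$. The ratio and $\grg$ together determine the ideal generated by $qb^*$, and hence determine $(a,b)$ up to $O(N^\eps)$ possibilities. The lemma now follows from (\ref{7.1}).
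\end{proof}

\section{Dimension growth}
In this section $P$ is a real progression of bounded rank and volume $N$. We begin with the points on lines.

\begin{lemma}\label{lemma8.1}
Let $X\subseteq \dbC^n$ be a surface which is not a cylinder over a curve. Then
$$\sum_\ell (|\ell \cap P^n|-1)_+\ll N^{1+\eps},$$
where the sum is over the lines $\ell$ contained in $X$.
\end{lemma}

\begin{proof} Since $X$ is not a cylinder, it contains $O(1)$ lines in each direction. It therefore suffices to count the non-zero vectors $\bfh\in (P-P)^n$ that are parallel to a line of $X$ meeting $P^n$. Any single direction contributes $O(N)$ such vectors, and so we may discard $O(1)$ directions at will. Since $X$ is not a plane, its lines form an algebraic family of bounded degree and dimension at most one. We may thus confine attention to one irreducible one-parameter family. Its lines sweep out a dense subset of $X$, and their directions are dense in a curve $\Gamma\subseteq \dbP^{n-1}$ of bounded degree.

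Choose linear forms $a(\bfh)$ and $b(\bfh)$, with bounded integral coefficients, having no common zero on $\Gamma$. Their values lie in a real progression of volume $O(N)$ with $\ome_0=0$, and they determine $\bfh$ up to $O(1)$ possibilities. We may suppose that $b\ne 0$. If $\deg \Gamma\ge 2$, we apply Lemma \ref{lemma7.3} to the curve $Y$ traced out by $(a/b,\bfh/b)$, for which $\deg_1Y=\deg \Gamma$.

Suppose then that $\Gamma$ is a line, so that the lines of our family are parallel to a fixed plane. We may assume that $\Gamma$ contains two real points, and hence that this plane is real. Since $X$ is not a plane, there is a real linear form $c$ that is constant on each line of the family, but not on $X$. On the lines that meet $P^n$, the value of $c$ lies in a real progression of bounded rank and volume $N^n$. As the line varies, the point $(a/b,c)$ traces out a curve $Y\subseteq \dbC\times \dbC$ of bounded degree on which neither coordinate is constant. When $\deg_1Y\ge 2$, we again apply Lemma \ref{lemma7.3}.

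In the remaining case, one has $G_1(a,b)=cG_0(a,b)$ on $Y$, where $G_0$ and $G_1$ are coprime binary forms of the same bounded degree $k\ge 1$. Let $\alpha$ be a linear factor of $G_0$, and let $\beta$ be one of $a$ and $b$ that is not proportional to $\alpha$. When $G_1-cG_0$ is written in terms of $\alpha$ and $\beta$, the coefficient of $\beta^k$ is non-zero and independent of $c$. We may suppose that $\alpha\beta\ne 0$. Then $\beta/\alpha$ is a root of a monic polynomial whose coefficients are fixed affine functions of $c$. These coefficients, together with $\alpha$ and $\beta$, lie in a single progression of bounded rank and volume $N^{O(1)}$. By Lemma \ref{lemma7.2}, each of the $O(N)$ values of $\beta$ admits $O(N^\eps)$ values of $\alpha$, and this completes the proof.
\end{proof}

\begin{lemma}\label{lemma8.2}
Let $X\subseteq \dbC^n$ be a surface of degree $d$ which is not a cylinder over a curve. Then $|X\cap P^n|\ll N^{\theta_d+\eps}$.
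\end{lemma}

\begin{proof} When $d\ge 3$, we apply Theorem \ref{theorem1.2}(i) with $\lam=\min\{2,\sqrt{d}\}$. The exceptional subvarieties are then points and lines, and $O(N^{\theta_d+\eps})$ of them cover $X\cap P^n$. The desired bound follows from Lemma \ref{lemma8.1}.

When $d=2$, the surface is a quadric in an affine space of dimension three. Its quadratic part has rank at least two, for otherwise $X$ would be a cylinder. A general hyperplane section is therefore a smooth conic with two points at infinity. Hence there is a linear form $\ell$, with bounded integral coefficients and not constant on $X$, such that all but $O(1)$ of the sections $\ell(x)=c$ are conics of this kind. The other sections contribute $O(N)$ points, by (\ref{1.1}). On each such conic there are affine functions $\ell_1$ and $\ell_2$ with $\ell_1\ell_2=1$, and the value of $\ell_1$ determines the point. By Lemma \ref{lemma7.2} with $k=1$, the conic has $O(N^\eps)$ points in $P^n$. Since $\ell$ takes $O(N)$ values on $P^n$, the lemma follows.
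\end{proof}

We pass to higher dimensions by taking linear sections, as in \cite{BHS2006, Ver2024}.

\begin{proof}[Proof of Theorem \ref{theorem1.1}]
By the theorem of Freiman and Ruzsa, it suffices to show that $|X\cap P^n|\ll N^{r-2+\theta_d+\eps}$. In view of Lemma \ref{lemma8.2}, we may suppose that $r\ge 3$.

By Bertini's theorem, the intersection of $X$ with a general affine space of codimension $r-2$ is an irreducible surface of degree $d$. We claim that it is not a cylinder. Recall that the points of multiplicity $d$ on a projective variety of degree $d$ are the points from which it is a cone, and that they form a linear space. Since $X$ is not a cylinder over a curve, the points of this type at infinity on its projective closure form a space of dimension at most $r-3$. A general linear space of codimension $r-2$ avoids them. Moreover, intersection with a general hyperplane preserves the multiplicity at every point of that hyperplane (see \cite[Proposition 4.5]{FEM2003}). Thus the closure of our surface has no point of multiplicity $d$ at infinity, and the claim follows.

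Consequently, there are a linear map $\ell:\dbC^n\rightarrow \dbC^{r-2}$ with bounded integral coefficients, and a non-zero polynomial $\Psi$ of bounded degree, with the following property. Whenever $\Psi(c)\ne 0$, the set $X\cap \ell^{-1}(c)$ is an irreducible surface of degree $d$ which is not a cylinder. The map $\ell$ takes $O(N^{r-2})$ values on $P^n$, and so Lemma \ref{lemma8.2} shows that these surfaces contribute $O(N^{r-2+\theta_d+\eps})$ points. The remaining points satisfy $\Psi(\ell(x))=0$. This equation defines a proper closed subset of $X$ of bounded degree, which by (\ref{1.1}) has $O(N^{r-1})$ points in $P^n$. The bound (\ref{1.2}) follows.
\end{proof}

\end{document}
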